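\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\rH}{\mathrm H}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\sT}{\mathsf T}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sm}{\mathrm{sm}}

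\begin{document}

\title[Automorphy of canonical forms]{Automorphy of canonical forms on moduli spaces of pointed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Langlands reciprocity predicts that the Galois representations in the cohomology of $\Mbar_{g,n}$ come from automorphic representations of level one. We prove this for the part of the cohomology generated by canonical forms when $4\le g\le 9$ and $n\le 22-g$. This range contains the first canonical forms in genus $4$, $5$ and $7$, which have degrees $25$, $27$ and $32$. The proof embeds this part, by an algebraic correspondence, in the cohomology of a local system on the moduli space of polarized K3 surfaces. Injectivity is detected on complete families of singular surfaces with a fixed hyperplane section. In genus one, the same correspondence realizes the cusp forms of weights $12$, $16$, $18$ and $20$ on the moduli space of elliptic K3 surfaces.
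\end{abstract}

\maketitle

\section{Introduction}

The canonical forms on $\Mbar_{1,n}$ are the cusp forms of weight $n+1$ for $\mathrm{SL}_2(\ZZ)$ (cf.~\cite{FP}). By Deligne \cite{De}, the Galois representations that they generate in the middle cohomology are those attached to Hecke eigenforms. The stack $\Mbar_{g,n}$ is smooth and proper over $\ZZ$ in every genus, so one expects a similar description in general. To state it, put $m=3g-3+n$ and let
$$\sT_{g,n}\subseteq \rH^m(\Mbar_{g,n},\QQ)$$
be the smallest sub-Hodge structure whose complexification contains $\rH^{m,0}$ and whose $\ell$-adic realizations are all stable under $\Gamma=\mathrm{Gal}(\overline\QQ/\QQ)$.

\begin{conjecture}[Langlands reciprocity for canonical forms]\label{conj}
There are cuspidal automorphic representations $\Pi_1,\dots,\Pi_s$ of general linear groups over $\QQ$, unramified at every prime, such that for every $\ell$ the semisimplification of $\sT_{g,n}\otimes\overline\QQ_\ell$ is the sum of the Galois representations of weight $m$ attached to the $\Pi_i$.
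\end{conjecture}

In genus $2$ the question is answered by the theory of Siegel modular threefolds \cite{We,Pe}. In genus $3$, Bergstr\"om, Faber and van der Geer \cite{BFG} found that Siegel modular forms account for only part of the cohomology. We refer to \cite{CR,Me,CFG} for the evidence that the rest is automorphic. For $g\ge4$ the Torelli map is no longer dominant. The known results there mostly concern cohomology of small degree, and are guided by the classification of Chenevier and Lannes \cite{CL} in motivic weight at most $22$; see \cite{CLP} and the survey \cite{Pa}. Canonical forms in genus $g\ge4$ have degree at least $25$. The space $\cM_{11,11}$ is exceptional: by Mukai \cite{Mu2} it is birational to a fibre power of the universal K3 surface, whose canonical forms are orthogonal modular forms \cite{Ma}. We know of no earlier case of Conjecture \ref{conj} with $4\le g\le9$ and $\sT_{g,n}\neq0$. We prove the following.

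\begin{theorem}\label{mainthm}
Conjecture \ref{conj} holds if $4\le g\le 9$ or $g=11$, and $n\le 22-g$. Moreover, each $\Pi_i$ is a self-dual representation of $\GL_{r_i}$ with regular infinitesimal character, and
$$r_i\le \frac{20}{23-g-n}.$$
In particular, $L(\sT_{g,n},s)=\prod_i L(\Pi_i,s-m/2)$ continues meromorphically and satisfies a functional equation.
\end{theorem}

The space $\sT_{g,n}$ is nonzero for $(g,n)=(4,16)$, $(5,15)$ and $(7,14)$ (Proposition \ref{exist}). In these three genera $\Mbar_{g,n}$ is uniruled for smaller $n$ \cite{Lo,FV}, so the theorem covers the first canonical forms. We do not identify the individual $\Pi_i$. The conjecture remains open for $n>22-g$, and in genus $10$ or at least $12$, where the general curve lies on no K3 surface.

Our method also produces algebraic cycles. Let $\mathscr F$ be the moduli stack of elliptic K3 surfaces with a section and irreducible fibres, which is open in an arithmetic quotient attached to $\mathrm{O}(2,18)$. Let $\cH$ be the local system of their second cohomology groups. For $w\in\{12,16,18,20\}$, the space $\sT_{1,w-1}$ is the realization of the motive of the cusp form of weight $w$.

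\begin{theorem}\label{elliptic}
For $w\in\{12,16,18,20\}$, the cycle of $(w-2)$-tuples of points that lie on one elliptic fibre induces an embedding
$$\sT_{1,w-1}\hookrightarrow \rH^{w-3}\bigl(\mathscr F,\cH^{\otimes (w-2)}\bigr)(w-3).$$
\end{theorem}

The occurrence of an elliptic cusp form below the middle degree is characteristic of lifts of Ikeda type \cite{Ik}. The Hodge and Tate conjectures predict that such lifts are induced by cycles; see \cite{Pa} for related cases where no construction is known.

Here is the idea of the proof. A pointed hyperplane section $(C,x_1,\dots,x_n)$ of a K3 surface $S$ determines a point of $\cM_{g,n}$ and a point of $S^n$. This correspondence maps $\rH^m(\Mbar_{g,n})$ to the cohomology in degree $m-2g$ of a $19$-dimensional Shimura variety, and that cohomology is automorphic. The difficulty is to show that no canonical form is sent to zero. The pointed hyperplane sections have codimension $n-g$ in the $n$-th power of the universal surface, and we compute their self-intersection on a complete family of surfaces through a fixed curve $C$. Such families exist up to dimension $22-2g$, which explains the bound on $n$. They may contain surfaces with irrational singularities, which lie outside the Shimura variety. A bound on Hodge numbers, coming from the action of the symmetric group, shows that the class cannot be supported on these surfaces.

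The automorphic input is Zhu's computation \cite{Zh} of the cohomology of orthogonal Shimura varieties. Through it, Theorem \ref{mainthm} depends on Arthur's endoscopic classification \cite{Ar}, and hence on the twisted weighted fundamental lemma assumed there. The geometric results, including Theorem \ref{elliptic}, do not.

\subsection*{Organization of the paper}
Section \ref{Sec2} collects the facts on Galois representations and Shimura varieties that we need. Section \ref{Sec3} studies the surfaces that have a given canonical curve as a hyperplane section. In Section \ref{Sec4} we define the transfer map and give a criterion for its injectivity. In Section \ref{Sec5} we construct the families required by the criterion and prove the theorems.

\section{Preliminary: Galois representations and Shimura varieties}\label{Sec2}

Cohomology has rational coefficients unless we indicate otherwise. We use the mixed Hodge structures of \cite{Sa} on cohomology with coefficients.

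\subsection{Structures}
By a \emph{structure} we mean a rational mixed Hodge structure $H$ with a continuous action of $\Gamma$ on $H\otimes\QQ_\ell$ for every $\ell$. An isomorphism $\iota:\overline\QQ_\ell\to\CC$ gives an action of $\Gamma$ on $H_\CC$, and we denote this representation by $H_\iota$. Letting $\ell$ and $\iota$ vary, we make $H_\CC$ a module over the free product $\Gamma^\ast$ of copies of $\Gamma$, one for each $\iota$.

\begin{lemma}\label{inj}
If a morphism of structures $\rH^m(\Mbar_{g,n})\to H$ is injective on $\rH^{m,0}$, then it is injective on $\sT_{g,n}$.
\end{lemma}

\begin{proof}
The primitive cohomology for an ample class defined over $\QQ$ is a substructure containing $\rH^{m,0}$. So it contains $\sT_{g,n}$, and the cup product polarizes $\sT_{g,n}$ up to sign. The kernel $T'\subseteq\sT_{g,n}$ of the morphism has no part of type $(m,0)$ or $(0,m)$. Its orthogonal complement in $\sT_{g,n}$ is therefore a substructure containing $\rH^{m,0}$. By minimality this complement is $\sT_{g,n}$, so $T'=0$.
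\end{proof}

\subsection{Automorphic Galois representations}
We call a cuspidal automorphic representation $\Pi$ of $\GL_r$ over $\QQ$ \emph{regular self-dual} if $\Pi\cong\Pi^\vee$ and its infinitesimal character consists of $r$ distinct elements of $\frac w2+\ZZ$, for some $w\in\ZZ$.

\begin{theorem}\label{galois}
For such $\Pi$ and $w$ and every $\iota:\overline\QQ_\ell\to\CC$, there is a semisimple $\ell$-adic representation $\rho_\iota(\Pi,w)$ of $\Gamma$ whose Euler factors at almost all primes are those of $L(\Pi,s-w/2)$. Moreover:
\begin{enumerate}
\item it is pure of weight $w$, and if it is unramified at $p\ne\ell$, then so is $\Pi$, and the Euler factors at $p$ agree \textup{(\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca})};
\item it is irreducible for at least one $\iota$ \textup{(\cite{PT})}.
\end{enumerate}
\end{theorem}

\subsection{Shimura varieties of orthogonal type}
Let $\Lambda$ be the lattice of signature $(2,19)$ given by the primitive cohomology of a K3 surface of genus $g$. It is the sum of $\langle 2-2g\rangle$, two hyperbolic planes and two copies of $E_8(-1)$. Hence $G=\mathrm{SO}(\Lambda_\QQ)$ is split at every finite place. For a neat level $K$, let $\Sh_K$ be the Shimura variety of $G$ over $\QQ$, and let $\Sh_K^\ast$ be its Baily--Borel compactification. An absolutely irreducible representation $V$ of $G$ defines a local system of weight $0$. The Hecke algebra acts semisimply on its intersection cohomology, so
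$$\IH^j(\Sh_K^\ast,V)_\CC=\bigoplus_\xi \xi^K\otimes W^j(\xi),$$
where $\xi$ runs over irreducible representations of $G(\Aff_f)$ and $\Gamma^\ast$ acts on $W^j(\xi)$.

\begin{theorem}[{\cite[Chapter 9]{Zh}}]\label{zhu}
If $W^j(\xi)\ne0$, there are a regular self-dual representation $\Pi$ of $\GL_r$ and an integer $d>|j-19|$, with $rd\le20$, such that $W^j(\xi)_\iota^{\mathrm{ss}}\cong\rho_\iota(\Pi,j)$ for every $\iota$.
\end{theorem}

This is Kottwitz's formula for $G$, which Zhu proves using \cite{Ar,Ta} and the comparison of stable trace formulas in \cite{Peng}. In detail, $\xi$ has a $20$-dimensional Arthur parameter $\boxplus_i\,\Pi_i[d_i]$. Its centralizer acts on the summands by distinct characters. Thus only one summand $\Pi[d]$ contributes to $\sum_j(-1)^jW^j(\xi)$, and it contributes $\pm\sum_j\rho_\iota(\Pi,j)$ for $j=20-d,22-d,\dots,18+d$. Purity separates the degrees.

\subsection{The universal K3 surface}
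For $g\ge3$, let $U_g$ be the open subscheme of the Hilbert scheme of $\PP^g_\QQ$ parametrizing smooth K3 surfaces embedded by a complete primitive linear system. It is smooth and geometrically irreducible of dimension $g^2+2g+19$. Let $\cH$ be the local system on $U_g$ with fibres $\rH^2(S)$.

\begin{proposition}\label{auto}
Let $k\le19$, and let $H\subseteq\rH^k(U_g,\cH^{\otimes n})$ be a substructure that is pure of weight $w=k+2n$. Then there are regular self-dual representations $\Pi_i$ of $\GL_{r_i}$, with $r_i(20-k)\le20$, such that $H_\iota^{\mathrm{ss}}\cong\bigoplus_i\rho_\iota(\Pi_i,w)$ for every $\iota$.
\end{proposition}

\begin{proof}
Let $F$ be the moduli space of K3 surfaces with a very ample primitive polarization of genus $g$, an orientation of the primitive cohomology and a neat level structure. The period map is an open immersion $F\to\Sh_K$ over $\QQ$. It identifies $\cH(1)$ with the local system of $\QQ\oplus\Lambda_\QQ$, compatibly with the Galois actions \cite[\S\S4--5]{MP}. Adding the orientation and level structure gives a finite \'etale cover $U'\to U_g$, and $H$ injects into $W_w\rH^k(U',\cH^{\otimes n})$.

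For a pure variation on a smooth variety, the lowest weight part of the cohomology is the image of the intersection cohomology of any compactification. In particular, it surjects onto the lowest weight part for any open subset. The variety $U'$ is open in a bundle of projective spaces over $F$, with fibres $\PP\,\mathrm{Hom}(\CC^{g+1},\rH^0(S,\cO(1)))$. Therefore $H$ is a subquotient of
$$\bigoplus_{i\ge0}\IH^{k-2i}\bigl(\Sh_K^\ast,(\QQ\oplus\Lambda_\QQ)^{\otimes n}\bigr)(-n-i).$$
By Theorems \ref{zhu} and \ref{galois}(2), each nonzero $W^j(\xi)$ is a simple $\Gamma^\ast$-module. So the $\Gamma^\ast$-module $H_\CC$ is a direct sum of Tate twists of modules $W^j(\xi)$ with $j\le k$. For each of them $d\ge20-k$.
\end{proof}

\section{Extensions of canonical curves}\label{Sec3}

In this section we work over $\CC$. For a normal surface $S$, we write $S_\sm$ for its smooth locus and $\widetilde S$ for its minimal resolution.

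\subsection{Admissible surfaces}

\begin{definition}
A projective surface $S$ is \emph{admissible} if it is normal and connected, $h^2(S,\cO_S)\le1$, and $\rH^1(\widetilde S)=0$.
\end{definition}

\begin{lemma}\label{adm}
If $S$ is admissible, then $\rH^1(S)=\rH^3(S)=0$ and $\dim F^2\rH^2(S,\CC)\le1$. In a flat projective family, admissibility is a Zariski open condition.
\end{lemma}

\begin{proof}
Let $S$ be normal and connected. The exceptional curves are independent in $\rH^2(\widetilde S)$, so $\rH^1(\widetilde S)=\rH^1(S_\sm)$. This group contains $\rH^1(S)$ and is dual to $\rH^3_c(S_\sm)=\rH^3(S)$. The kernel of $\rH^2(S)\to\rH^2(\widetilde S)$ has weights at most $1$. Hence
$$\dim F^2\rH^2(S,\CC)\le h^2(\widetilde S,\cO)\le h^2(S,\cO),$$
which proves the first assertion.

The only condition whose openness is not standard is $\rH_1(S_\sm)=0$. Let $D\subset S_\sm$ be a smooth hyperplane section. Since $S\setminus D$ is affine, $\rH^3_D(S)\to\rH^3(S)$ is onto. Equivalently,
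\begin{equation}\label{lef}
\rH_1(D)\longrightarrow\rH_1(S_\sm)\quad\text{is surjective.}
\end{equation}
If $\rH_1(S_\sm)=0$, a basis of $\rH_1(D)$ bounds compact rational chains in $S_\sm$. The curve $D$ and these chains deform to the nearby fibres, where \eqref{lef} again gives $\rH_1(S_\sm)=0$. So the condition is open in the classical topology. It is also constructible, hence Zariski open.
\end{proof}

\subsection{The variety of extensions}
Let $C\subset\PP^{g-1}$ be a smooth canonical curve of genus $g\ge3$, with ideal $I\subset\CC[x]=\CC[x_1,\dots,x_g]$. We regard $\PP^{g-1}$ as the hyperplane $\{t=0\}$ in $\PP^g$. An \emph{extension} of $C$ is a surface in $\PP^g$ defined by a homogeneous ideal $J\subset\CC[x,t]$ such that $J+(t)=I+(t)$ and $t$ is a non-zero-divisor modulo $J$. For instance, the cone over $C$ with any vertex outside $\{t=0\}$ is an extension. So is every $S\in U_g$ with $S\cap\{t=0\}=C$, because $S$ is arithmetically Cohen--Macaulay \cite{SD}.

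The following description goes back to Pinkham's theory of deformations of negative weight \cite{Pi}; see also \cite{CDS}.

\begin{lemma}\label{ext}
The extensions of $C$ form a flat family over a closed subvariety $X(C)$ of a vector space $A$. Rescaling $t$ induces a linear action of $\Gm$ on $A$, with positive weights, that preserves $X(C)$.
\end{lemma}

\begin{proof}
Choose homogeneous generators $f_i$ of $I$ and a graded complement $R$ of $I$ in $\CC[x]$. For an extension $J$, we have $\CC[x,t]=J\oplus R[t]$. Thus $J$ contains unique homogeneous elements
$$F_i=f_i+\sum_{j\ge1}t^ja_{ij},\qquad a_{ij}\in R,$$
and they generate $J$ by Nakayama's lemma. Let $A$ be the space of all tuples $(a_{ij})$ of the appropriate degrees, with $a_{ij}$ in weight $j$.

For an arbitrary tuple, the ideal $J=(F_i)$ satisfies $J+(t)=I+(t)$. Hence $\dim J_e\ge\dim I[t]_e$ in each degree $e$. Equality holds for all $e$ exactly when $t$ is a non-zero-divisor. These rank conditions are closed, and they define $X(C)$, which we take reduced. The Hilbert function is constant on $X(C)$, so the family is flat.
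\end{proof}

The next lemma is a case of Epema's classification \cite{Ep}. We give a direct proof.

\begin{lemma}\label{cone}
If the Jacobian of $C$ is simple, every extension $S$ of $C$ is admissible or a cone over $C$.
\end{lemma}

\begin{proof}
The canonical ring of $C$ is Gorenstein with $a$-invariant $1$. So $S$ is arithmetically Gorenstein with $\omega_S\cong\cO_S$. In particular, it is connected and $h^2(S,\cO_S)=1$. It is smooth along the ample divisor $C$, so it has finitely many singular points and is normal. The canonical class of $\widetilde S$ is supported on the exceptional locus.

By \eqref{lef}, the Jacobian of $C$ surjects onto the Albanese variety of $\widetilde S$. If $S$ is not admissible, the irregularity of $\widetilde S$ is therefore $g\ge3$. The curve $C$ is nef and big on $\widetilde S$, and $K_{\widetilde S}\cdot C=0$. If $\widetilde S$ were not ruled, the Hodge index theorem would make the canonical class of its minimal model numerically trivial, and the irregularity would be at most $2$.

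So $\widetilde S$ is ruled over a curve of genus $g$. The curve $C$ dominates this base, and maps isomorphically onto it by the Hurwitz formula. A general ruling thus maps to a line in $S$. It has degree $-2$ against $K_{\widetilde S}$, so the line passes through a singular point of $S$. As there are finitely many singular points, $S$ is a cone.
\end{proof}

\begin{proposition}\label{codim}
Let $4\le g\le9$ or $g=11$, and let $C$ be very general. There is an irreducible closed $\Gm$-stable subvariety $X\subseteq X(C)$ whose general point lies in $U_g$, and in which the non-admissible surfaces have codimension at least $23-2g$.
\end{proposition}

\begin{proof}
By \cite{Mu1,MM}, the rational map $S\mapsto S\cap\{t=0\}$ from $U_g$ to the space of canonical curves in $\PP^{g-1}$ is dominant. The target has dimension $g^2+3g-4$, so the fibre over $C$ has dimension $23-g$. Let $X$ be the closure in $X(C)$ of a component of this fibre. Cones over $C$ depend on $g$ parameters, and Lemma \ref{cone} applies.
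\end{proof}

\section{The transfer to a family of surfaces}\label{Sec4}

Fix $g\ge1$ and $n\ge g$. To treat genus one at the same time, write $\cM=\cM_g$ and $\Mbar_n=\Mbar_{g,n}$ if $g\ge2$, and $\cM=\cM_{1,1}$ and $\Mbar_n=\Mbar_{1,n+1}$ if $g=1$. We identify the cohomology of $\Mbar_n$ with that of its coarse space, and set
$$m=\dim\Mbar_n,\qquad c=n-g,\qquad k=m-2g.$$

Let $\pi:\cS\to B$ be a flat projective family of admissible surfaces over a smooth irreducible variety of dimension $b$, with a relatively ample line bundle $\cO(1)$. Suppose we are given a $B$-morphism from $\cS$ to a $\PP^g$-bundle $P\to B$. By a \emph{hyperplane section} we mean the preimage of a hyperplane in a fibre of $P$. We assume that a general hyperplane section is a smooth connected curve of genus $g$. If $g=1$, we also assume that the family of smooth hyperplane sections has a zero section.

We write $\cH=R^2\pi_\ast\QQ$. The $n$-th fibre powers of $\cS$ and of the smooth locus of $\pi$ are denoted by $\cS^n$ and $\cS^n_\sm$. The variety $\cS^n_\sm$ is smooth.

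\subsection{The correspondence}
Let $Y^\circ$ be the variety of smooth hyperplane sections $C$ with $n$ distinct points $x_i\in C$ whose images span the hyperplane. If $g=1$, we also require the points to differ from the origin. Then $Y^\circ$ is smooth and irreducible of dimension
$$a=b+g+n.$$
The points determine the hyperplane, so $Y^\circ\to\cS^n_\sm$ is a locally closed embedding of codimension $c$. Let $P^\vee$ be the dual projective bundle. In $\cS_\sm^n\times_BP^\vee$, the variety $Y^\circ$ is locally cut out by the $n$ conditions $x_i\in C$. Its normal bundle $N$ in $\cS^n_\sm$ therefore fits into an exact sequence
\begin{equation}\label{normal}
0\longrightarrow T_{P^\vee/B}\longrightarrow\bigoplus_{i=1}^nN_{C/S}|_{x_i}\longrightarrow N\longrightarrow0.
\end{equation}
Let $Y$ be a resolution of the closure of $Y^\circ$ in $\cS^n\times\Mbar_n$ that is an isomorphism over $Y^\circ$. It comes with a proper map $p:Y\to\cS^n$ and a map $q:Y\to\Mbar_n$.

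We need a K\"unneth projector. Write $\pi_\ast$ for the trace $R\pi_\ast\QQ\to\QQ(-2)[-4]$. Put $h=c_1(\cO(1))$, $\nu=\pi_\ast(h^2)$ and
$$o=\frac{h^2}{\nu}-\frac{\pi^\ast\pi_\ast(h^4)}{2\nu^2}.$$
Then $\pi_\ast(o)=1$ and $\pi_\ast(o^2)=0$. Hence $u\mapsto\pi^\ast\pi_\ast(ou)$ and $u\mapsto o\,\pi^\ast\pi_\ast(u)$ are orthogonal idempotents of $R\pi_\ast\QQ$. They split off $R^0\pi_\ast\QQ$ and $R^4\pi_\ast\QQ$. By Lemma \ref{adm}, the complementary summand is $\cH[-2]$.

Let $\pi_i:\cS^n\to\cS^{n-1}$ forget the $i$-th point, and let $o_i$ be the class $o$ on the $i$-th factor. On $\rH_c^\ast(\cS^n)$ we obtain commuting idempotents
$$r_i(u)=\pi_i^\ast\pi_{i\ast}(o_iu)+o_i\,\pi_i^\ast\pi_{i\ast}(u),\qquad \theta=\prod_{i=1}^n(1-r_i).$$
They are morphisms of mixed Hodge structures and commute with base change in $B$. For a locally closed subset $B'\subseteq B$, set
$$H(B')=\theta\,\rH_c^{2a-m}(\cS^n|_{B'})=\rH_c^{2b-k}(B',\cH^{\otimes n}).$$
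The correspondence gives an $\mathfrak S_n$-equivariant morphism of mixed Hodge structures
$$\sigma=q_\ast p^\ast:H(B)\longrightarrow\rH^m(\Mbar_n)(m-a).$$

\begin{definition}
Let $U\subseteq B$ be a dense open subset over which $\pi$ is smooth. The \emph{transfer map}
$$\tau_U:\rH^m(\Mbar_n)\longrightarrow\rH^k(U,\cH^{\otimes n})(c)$$
is the transpose, under Poincar\'e duality, of the composite of $H(U)\to H(B)$ with $\sigma$.
\end{definition}

The transfer map is induced by an algebraic cycle. If the data are defined over $\QQ$, it is a morphism of structures.

\subsection{Test families}

\begin{definition}\label{test}
A \emph{test family} consists of a connected variety $M$ \'etale over $\cM$, with universal curve $\cC\to M$, a smooth projective morphism $Z\to M$ with connected fibres of dimension $c$, and a morphism $Z\to P^\vee$ whose family of hyperplane sections is identified with $\cC\times_MZ$. We require the following.
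\begin{enumerate}
\item The restriction of $\cO(1)$ to $\cC\times_MZ$ is a tensor product of line bundles pulled back from $\cC$ and from $Z$.
\item Each fibre $Z_y$ carries a line bundle $L$ with $\int_{Z_y}c_1(L)^c\ne0$, such that $T_{P^\vee/B}$ pulls back to $L^{\oplus g}$ and $N_{C/S}$ restricts to $L$ on $\{x\}\times Z_y$ for every $x\in\cC_y$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{transfer}
If a test family exists, then $\tau_U$ is injective on $\rH^{m,0}(\Mbar_n)$ for every $U$.
\end{theorem}

We first prove the corresponding statement over the whole of $B$.

\begin{proposition}\label{nonzero}
If a test family exists, the complexified image of $\sigma$ contains $\rH^{m,0}(\Mbar_n)$.
\end{proposition}

\begin{proof}
The image is a rational sub-Hodge structure. So it suffices to show that no nonzero $\omega\in\rH^{m,0}$ is orthogonal to it. Define a functional on $\rH_c^{2a-m}(\cS^n,\CC)$ by
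$$\varphi(u)=\int_Yp^\ast u\cup q^\ast\omega.$$
We must show that $\varphi\circ\theta\ne0$.

Any functional $\psi$ on $\rH_c^\ast(\cS^n,\CC)$ restricts to $\rH_c^\ast(\cS^n_\sm,\CC)$. By Poincar\'e duality it defines a class $[\psi]\in\rH^\ast(\cS^n_\sm,\CC)$. We have
$$\varphi\circ\theta=\varphi-\sum_i\varphi_i\circ r_i,\qquad \varphi_i=\varphi\circ\prod_{l<i}(1-r_l).$$
The functional $\varphi_i\circ r_i$ is the sum of a functional of $\pi_{i\ast}(o_iu)$ and a functional of $\pi_{i\ast}(u)$. On the smooth locus, the transpose of $\pi_{i\ast}$ is $\pi_i^\ast$. Therefore
\begin{equation}\label{decomp}
[\varphi\circ\theta]=[\varphi]-\sum_i\bigl(o_i\cup\pi_i^\ast\alpha_i+\pi_i^\ast\beta_i\bigr)
\end{equation}
for some $\alpha_i,\beta_i\in\rH^\ast(\cS^{n-1}_\sm,\CC)$.

Let $M_n$ be the $n$-th fibre power of $\cC$ over $M$, a variety of dimension $m$. Put $Z_n=M_n\times_MZ$. The test family gives maps
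$$M_n\xleftarrow{\ f\ }Z_n\xrightarrow{\ e\ }\cS^n_\sm,$$
compatible with forgetting points, and $f$ is smooth and projective. By Definition \ref{test}(1), the class $h$ on the $i$-th factor pulls back to $f^\ast\kappa_i+\zeta$. Here $\kappa_i$ is a divisor class on $M_n$, and $\zeta$ comes from $Z$. Choose a dense open set $M_n^\circ\subseteq M_n$ on which all $\kappa_i$ vanish, and such that $e$ maps $f^{-1}(M_n^\circ)$ into $Y^\circ$. For the latter, we need only make the points distinct and spanning, which is possible because $n\ge g$. We apply $f_\ast e^\ast$ to \eqref{decomp} and restrict to $M_n^\circ$.

Choose an open subset of $\cS^n_\sm$ in which $Y^\circ$ is closed. On it, $[\varphi]$ is the Gysin image of $q^\ast\omega$, up to sign. The self-intersection formula gives
$$e^\ast[\varphi]=\pm f^\ast\omega\cup e^\ast c_c(N)\quad\text{on } f^{-1}(M_n^\circ),$$
where we also write $\omega$ for its pullback to $M_n^\circ$. By \eqref{normal} and Definition \ref{test}(2), the total Chern class of $N$ on a fibre of $f$ is $(1+c_1(L))^{n-g}$. Hence
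$$f_\ast e^\ast[\varphi]=\pm\Bigl(\int_{Z_y}c_1(L)^c\Bigr)\,\omega\in F^m\rH^m(M_n^\circ,\CC).$$
This class is nonzero, because $\omega$ extends to a nonzero holomorphic form on a smooth compactification of $M_n^\circ$.

For the other terms, $e^\ast o_i$ is a polynomial in $f^\ast\kappa_i$ with coefficients pulled back from $Z$. By the projection formula and base change, the $i$-th term of the sum in \eqref{decomp} contributes a class pulled back along the $i$-th projection $M_n^\circ\to M_{n-1}$. Since $\dim M_{n-1}=m-1$, we have $F^m\rH^m(M_{n-1},\CC)=0$. By strictness, the span of these pullbacks meets $F^m\rH^m(M_n^\circ,\CC)$ only in zero. So these terms cannot cancel $f_\ast e^\ast[\varphi]$, and $\varphi\circ\theta\ne0$.
\end{proof}

In the proof, the spanning condition is used uniformly along $Z_y$. We regard this as part of Definition \ref{test}: the linear system cut on $\cC_y$ by hyperplanes is the canonical system. This holds in both of our applications.

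\subsection{Removing the singular surfaces}
Let $\varepsilon\in\QQ[\mathfrak S_n]$ be the central idempotent that projects onto the isotypic components whose partitions $\mu$ satisfy $\mu_1\le g$.

\begin{lemma}\label{hodge}
The idempotent $\varepsilon$ acts as the identity on $\rH^{m,0}(\Mbar_n)$. For every proper closed subset $\Delta\subset B$, we have $F^a\bigl(\varepsilon H(\Delta)_\CC\bigr)=0$.
\end{lemma}

\begin{proof}
Canonical forms on $\Mbar_n$ give sections of $K_\cM\otimes\mathbb E^{\otimes n}$, where $\mathbb E$ is the Hodge bundle. The group $\mathfrak S_n$ acts by permuting the factors, twisted by the sign character. Since $\mathbb E$ has rank $g$, Schur--Weyl duality gives the first assertion.

Let $T=\rH^2(S,\CC)$ for an admissible surface $S$. It has $F^3T=0$ and $\dim F^2T\le1$. Because $T$ lies in even degree, $\mathfrak S_n$ acts on $T^{\otimes n}$ without signs. So $\varepsilon T^{\otimes n}$ is a sum of Schur modules $\mathbb S_\mu T$ with $\mu_1\le g$. A basis vector of $T$ occurs at most $\mu_1$ times in a weight of $\mathbb S_\mu T$. Hence
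$$F^{n+g+1}(\varepsilon T^{\otimes n})=0.$$

Stratify $\Delta$ by smooth varieties $D$ on which $\cH$ is an admissible variation of mixed Hodge structure. Let $\mathcal V$ be a weight-graded piece of $\varepsilon\cH^{\otimes n}|_D$. The step $F^{-n-g}$ of the Hodge filtration is the whole logarithmic de Rham complex of $\mathcal V^\vee$, so it is all of $\rH^\ast(D,\mathcal V^\vee)_\CC$. By Poincar\'e duality,
$$F^{n+g+\dim D+1}\rH_c^\ast(D,\mathcal V)_\CC=0.$$
Since $n+g+\dim D+1\le a$, the long exact sequences of the weight filtration and the stratification give the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
In $\rH^m(\Mbar_n,\CC)(m-a)$, the subspace $F^a$ is $\rH^{m,0}$. By Proposition \ref{nonzero}, strictness and the first assertion of Lemma \ref{hodge}, the map $\sigma$ sends $F^a(\varepsilon H(B)_\CC)$ onto $\rH^{m,0}$. The sequence
$$\varepsilon H(U)\longrightarrow\varepsilon H(B)\longrightarrow\varepsilon H(B\setminus U)$$
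is exact and remains so on $F^a$, where its last term vanishes. So the complexified image of $H(U)$ under $\sigma$ contains $\rH^{m,0}$. As the image is rational, it also contains $\rH^{0,m}$. Thus no nonzero canonical form is orthogonal to it.
\end{proof}

\section{Complete families and automorphy}\label{Sec5}

\subsection{Construction of test families}

\begin{proposition}\label{K3}
Let $4\le g\le9$ or $g=11$, and $g\le n\le22-g$. Then there is an embedding of structures
$$\sT_{g,n}\hookrightarrow\rH^{n+g-3}(U_g,\cH^{\otimes n})(n-g).$$
\end{proposition}

\begin{proof}
Let $W$ be the closure of $U_g$ in the Hilbert scheme, with $\Gm$ acting by rescaling $t$. Choose a complex curve $C$ that is generic over $\overline\QQ$ among canonical curves. Take $X\subseteq A$ as in Proposition \ref{codim}. It has an equivariant map to $W$.

\emph{A complete family over $\CC$.} Let $w_0,\dots,w_l$ be the weights of $A$. The map
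$$\Aff^{l+1}\to A,\qquad (y_i)\mapsto(y_i^{w_i}),$$
is finite, surjective and equivariant. A component of the preimage of $X$ that dominates $X$ is the cone over a projective variety in $\PP^l$. In this variety, the non-admissible surfaces have codimension at least $23-2g>c$. Let $Z_0$ be a component of a general linear section of dimension $c$. Every point of $Z_0$ gives an admissible surface, and a general point gives a smooth K3 surface.

\emph{The base.} Put
$$W'=\bigl(W\times(\Aff^{l+1}\setminus\{0\})\bigr)/\Gm.$$
The universal surface descends to $W'$, inside the $\PP^g$-bundle $P$ obtained from $\PP^g$ in the same way. By Lemma \ref{adm}, the admissible surfaces form an open subset of $W'$, and it is defined over $\QQ$. Let $B$ be a projective resolution of this subset over $\QQ$ that is an isomorphism over its smooth locus. The chart $y_0\ne0$ gives a dense open subset $U=U_g\times\Aff^l$ of $B$, over which the family is pulled back from $U_g$.

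The equivariant map from the cone over $Z_0$ to $W$ defines a morphism $Z_0\to W'$. It lands in the admissible locus and sends a general point to the smooth locus. So it lifts to a morphism $Z_1\to B$ from a smooth projective variety $Z_1$ birational to $Z_0$. The hyperplane $\{t=0\}$ lifts it further to $P^\vee$.

\emph{The conditions of Definition \ref{test}.} The group $\Gm$ fixes $\{t=0\}$ pointwise. Hence the family of hyperplane sections over $Z_1$ is the constant canonical curve $C\times Z_1$, and $\cO(1)$ restricts to the pullback of $\omega_C$. The group acts on the normal direction with weight $\pm1$. So the normal bundle of the hyperplane is $\cO_{\PP^{g-1}}(1)\boxtimes L$, where $L$ is the pullback of $\cO_{\PP^l}(\pm1)$. It follows that $N_{C/S}=\omega_C\boxtimes L$ and $T_{P^\vee/B}=L^{\oplus g}$. Finally,
$$\int_{Z_1}c_1(L)^c=\pm\deg Z_0\ne0.$$

\emph{Varying the curve.} These data are defined over a finitely generated extension of $\overline\QQ$, so they spread out over a variety. This variety dominates $\cM_g$ because $C$ is generic. Restricting to a suitable locally closed subvariety that is \'etale over $\cM_g$, we obtain a test family. By Theorem \ref{transfer} and Lemma \ref{inj}, $\tau_U$ is injective on $\sT_{g,n}$. Its target is $\rH^k(U_g,\cH^{\otimes n})(c)$, with $k=n+g-3$.
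\end{proof}

\subsection{Elliptic K3 surfaces}

\begin{proof}[Proof of Theorem \ref{elliptic}]
Here $g=1$, $n=w-2$ and $c=k=w-3\le17$. Let $W=\Aff^{22}$ be the space of Weierstrass surfaces
$$y^2=x^3+\alpha(s,t)\,x+\beta(s,t),\qquad\deg\alpha=8,\quad\deg\beta=12,$$
mapped to $\PP^1$ by $(s:t)$. The group $\Gm$ acts by rescaling $t$. For $\cO(1)$ we take three times the zero section plus a large multiple of the anticanonical class of $\PP^1$. This choice descends to the moduli stack.

Fix a generic elliptic curve $y^2=x^3+\alpha_0x+\beta_0$. The surfaces with $\alpha(1,0)=\alpha_0$ and $\beta(1,0)=\beta_0$ form an affine space $X=\Aff^{20}$, on which $\Gm$ acts with positive weights. Each of them is a local complete intersection with isolated singularities and trivial dualizing sheaf. Its resolution is irregular only if its minimal Weierstrass model is a product. This means that $(\alpha,\beta)=(\alpha_0u^4,\beta_0u^6)$ for a quadratic form $u$ with $u(1,0)=1$. So the non-admissible surfaces have codimension $18>c$ in $X$.

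The proof of Proposition \ref{K3} now applies to this $W$ and $X$, with $U_g$ replaced by the locus of smooth Weierstrass surfaces. It shows that $\tau_U$ is injective on $\sT_{1,w-1}$. Both the cycle and the projector $\theta$ are pulled back along the smooth map $U\to\mathscr F$. Hence $\tau_U$ factors through $\rH^{w-3}(\mathscr F,\cH^{\otimes n})(w-3)$.
\end{proof}

\subsection{Existence of canonical forms}

\begin{proposition}\label{exist}
We have $\sT_{g,n}\ne0$ for $(g,n)=(4,16)$, $(5,15)$ and $(7,14)$.
\end{proposition}

\begin{proof}
The canonical class of the stack $\Mbar_g$ is $13\lambda-2\delta$. On $\Mbar_{g,n}$ we have
$$K_{\Mbar_{g,n}}=K_{\Mbar_g}+\sum_i\omega_i+\sum_{|I|\ge2}(|I|-2)\,\delta_{0,I},$$
where $\omega_i$ is the relative dualizing sheaf pulled back from the $i$-th copy of $\Mbar_{g,1}$. So it suffices to find a nonzero section of $\mathbb E^{\otimes n}(13\lambda-2\delta)$ on $\Mbar_g$. Note that $\det\mathbb E$ is a summand of $\mathbb E^{\otimes g}$.

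By \cite{HM}, the trigonal divisor in $\Mbar_5$ has class $8\lambda-\delta_0-4\delta_1-6\delta_2$. Hence $16\lambda-2\delta$ is effective, which settles $(5,15)$. The tetragonal divisor in $\Mbar_7$ has class $15\lambda-2\delta_0-9\delta_1-15\delta_2-18\delta_3$. Hence $15\lambda-2\delta$ is effective, which settles $(7,14)$.

In genus $4$, the Schottky form $J$ is a cusp form of weight $8$ that vanishes simply on the Jacobian locus \cite{Ig}. Its differential gives a nonzero section of $\mathrm{Sym}^2\mathbb E\,(8\lambda)$. This section vanishes on $\delta_0$ because $J$ is cuspidal. It vanishes on $\delta_1$ and $\delta_2$ because $J$ vanishes on the product loci and is even in the off-diagonal block of the period matrix. Its square is a nonzero section of $\mathbb E^{\otimes4}(16\lambda-2\delta)$, which settles $(4,16)$.
\end{proof}

\subsection{Proof of the main theorem}
If $n<g$, a general $n$-pointed curve moves in a Lefschetz pencil on a K3 surface, with the marked points among the base points. So $\Mbar_{g,n}$ is uniruled (cf.~\cite{Lo}) and $\sT_{g,n}=0$.

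Suppose that $g\le n\le22-g$, so that $k=n+g-3\le19$. By Proposition \ref{K3}, $\sT_{g,n}(-c)$ is a substructure of $\rH^k(U_g,\cH^{\otimes n})$. It is pure of weight $m+2c=k+2n$. Proposition \ref{auto} gives regular self-dual representations $\Pi_i$ of $\GL_{r_i}$, with $r_i(23-g-n)\le20$, such that
$$(\sT_{g,n})_\iota^{\mathrm{ss}}\cong\bigoplus_i\rho_\iota(\Pi_i,m)\qquad\text{for every }\iota.$$

Let $p$ be any prime, and choose $\ell\ne p$. Since $\Mbar_{g,n}$ is smooth and proper over $\ZZ$, its $\ell$-adic cohomology is unramified at $p$ \cite{BE}. By Theorem \ref{galois}(1), every $\Pi_i$ is unramified at $p$, and the Euler factors at $p$ agree. Thus the $\Pi_i$ have level one and $L(\sT_{g,n},s)=\prod_iL(\Pi_i,s-m/2)$. The continuation and functional equation are those of the standard $L$-functions of the $\Pi_i$. This proves Theorem \ref{mainthm}. \qed

\end{document}
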